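\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\GG}{{\cal G}}
\newcommand{\OO}{{\cal O}}
\newcommand{\kk}{{\overline k}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\mult}{mult}
\begin{document}

\begin{center}
\large\bf Birational geometry of algebraic varieties\\
fibred into non-rigid Fano threefolds
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
We prove an analogue of Sarkisov's theorem for fibrations into Fano threefolds over a base of any dimension, with no rigidity assumption on the generic fibre and no restriction on the special fibres. If the non-Jacobian part of the intermediate Jacobian degenerates along a sufficiently large divisor, then every structure of a Mori fibre space on the total space is defined over the base. In particular, every non-singular, sufficiently twisted fibration into cubic threefolds is non-rational, and all its birational self-maps are fibre-wise. We also show that rationally connected threefolds with no canonical fibration are birationally bounded.

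Bibliography: 22 titles.
\end{quote}

\noindent 14E05, 14E07, 14E08, 14E30

\section*{Introduction}

{\bf 0.1. Statement of the main result.} We work over $\CC$. A guiding principle of birational rigidity says that a Fano fibre space which is sufficiently twisted over its base remembers its projection. It has been confirmed for conic bundles \cite{Sa}, for pencils of del Pezzo surfaces of low degree \cite{P98}, and for several classes of fibrations over higher-dimensional bases \cite{P15,P17,P24}. In these theorems the generic fibre is birationally rigid, and the proofs start from that fact. They do not apply, for instance, to fibrations into cubic threefolds, because a cubic threefold is birational to conic bundles, to del Pezzo fibrations and to other Fano threefolds.

Here we establish the principle for three-dimensional fibres without assuming that they are rigid. Twistedness is measured as follows.

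Let $F$ be a non-singular projective rationally connected threefold. Its intermediate Jacobian is, in a unique way, a product of indecomposable principally polarized abelian varieties. Let $G(F)\subset H^3(F,\QQ)$ be the subspace given by the factors that are not Jacobians of curves. By \cite[\S 3]{CG}, pull back under a birational morphism identifies these subspaces. In particular, $G(F)=0$ if $F$ is rational.

Let $\pi\colon V\to S$ be a surjective morphism of projective varieties, with $V$ normal and $S$ non-singular, whose general fibre is a Fano threefold with terminal singularities. We call $V/S$ a {\it fibration into Fano threefolds}. The spaces $G$ of the very general fibres of a resolution of $V$ form a local system $\GG$ on a dense open subset of $S$, which depends only on the birational type of $V$ over $S$. The {\it degeneracy divisor} $\Delta$ is the sum of the prime divisors of $S$ around which the local monodromy $\gamma$ of $\GG$ satisfies $\gamma^2\neq1$.

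{\bf Theorem 0.1.} {\it For every $n\geqslant1$ there is $\varepsilon_n>0$ with the following property. Let $V/S$ be a fibration into Fano threefolds with $\dim S=n$. Assume that for some $\varepsilon\in(0,\varepsilon_n]$ the pair $(S,\varepsilon\Delta)$ is canonical and the class
$$
K_S+\varepsilon\Delta
$$
is pseudo-effective. Then for every birational map $\chi\colon V\dashrightarrow V'$ onto the total space of a Mori fibre space $\pi'\colon V'\to S'$ there is a dominant rational map $\beta\colon S'\dashrightarrow S$ such that $\pi=\beta\circ\pi'\circ\chi$.}

Mori fibre spaces are always $\QQ$-factorial and terminal. For $S=\PP^1$ the assumption says only that $\Delta$ has at least $N$ points, where $N$ is an absolute constant. The map $\beta$ need not be birational: a pencil of hyperplane sections turns a fibration into cubic threefolds into a fibration into cubic surfaces over $S\times\PP^1$. The theorem says that all the structures on $V$ come from the generic fibre $F_\eta$.

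{\bf Corollary 0.1.} {\it Under the assumptions of Theorem 0.1, $V$ is not birational to a Mori fibre space over a base of dimension less than $n$. In particular, $V$ is non-rational. If the class group of $F_\eta$ has rank one, then every birational self-map of $V$ is fibre-wise, and there is an exact sequence}
$$
1\to\Bir F_\eta\to\Bir V\to\Bir S.
$$

The constants $\varepsilon_n$ come from boundedness theorems and are not computed. If $\GG=0$, for example if the fibres are geometrically rational, the theorem gives nothing new.\vspace{0.2cm}

{\bf 0.2. Fibrations into cubic threefolds.} Let ${\cal L}$ be a locally free sheaf of rank 5 on $S$, and let $V\subset\PP({\cal L})$ be a non-singular prime divisor of degree 3 on the fibres. The discriminant of a cubic form in five variables, a polynomial of degree 80, defines an effective divisor ${\cal D}$ on $S$. Here no generality assumption is needed.

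{\bf Theorem 0.2.} {\it There is $\delta_n>0$, depending only on $n=\dim S$, such that the conclusions of Theorem 0.1 and Corollary 0.1 hold for $V/S$ whenever $K_S+\delta_n{\cal D}$ is pseudo-effective. In particular, they hold for every non-singular hypersurface of bidegree $(l,3)$ in $\PP^n\times\PP^4$ with $l\geqslant(n+1)/(80\delta_n)$.}\vspace{0.2cm}

{\bf 0.3. Mori structures on threefolds.} The role of rigidity of the fibre is played by a boundedness property of all its Mori fibre spaces. We prove it over the field $\CC(S)$. Over $\CC$ it takes the following form.

{\bf Theorem 0.3.} {\it There is a bounded family ${\cal B}$ of three-dimensional fibrations such that every non-rational rationally connected threefold $F$ has one of the following properties:

{\rm (i)} there is a rational fibration $F\dashrightarrow Q$ over a curve or a surface, preserved by $\Bir F$, which factors through the projection of every Mori fibre space birational to $F$;

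{\rm (ii)} every Mori fibre space birational to $F$ is square birational to a member of ${\cal B}$.

Property {\rm (ii)} holds if $F$ is birational to a terminal Fano threefold.}

Square birational means that there is a birational map of the bases identifying the generic fibres. Thus, outside finitely many families of birational types, a rationally connected threefold has a canonical fibration.

Non-rationality is essential. The threefolds $u^2-a(s)v^2=b(s)x^2+c(s)$ are rational, being quadrics over $\CC(s)$. As conic bundles over the $(s,x)$-plane, they are ramified along curves of arbitrarily large genus.\vspace{0.2cm}

{\bf 0.4. The structure of the paper.} We factor $\chi$ into Sarkisov links and consider the first link that is not defined over $S$. In \S 1 we bound the Mori fibre space from which it starts along the fibres of $\pi$, however long the preceding chain is. This also proves Theorem 0.3. The link itself supplies rational curves that are not contained in fibres of $\pi$ and meet the degenerate locus of that Mori fibre space in boundedly many points. In \S 2 we estimate log pluricanonical direct images on such curves. In \S 3 we deduce that $\GG$ has few singular points on them, which proves Theorem 0.1. Theorem 0.2 is proved in \S 4.\vspace{0.2cm}

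{\bf 0.5. Historical remarks.} The model for Theorem 0.1 is Sarkisov's theorem on conic bundles with $|4K_S+\Delta|\neq\emptyset$ \cite{Sa}. Our starting point is Pukhlikov's work \cite{P15,P17,P24}, where the conditions imposed on every fibre also limit the dimension of the base. Other methods prove non-rationality without describing the Mori structures. Very general hypersurfaces of bidegree $(l,3)$, $l\geqslant2$, in $\PP^1\times\PP^4$ are not stably rational \cite{NO}, and quantum cohomology gives further obstructions \cite{KKPY}.

Brown, Corti and Zucconi \cite[Proposition 6]{BCZ} stated, with a brief sketch, that the Mori fibre spaces birational to Fano threefolds are bounded up to square equivalence. By the example above, rational threefolds must be excluded. Their sketch treats the links over a point; the work in \S 1 is to control arbitrarily long chains of links over curves and surfaces.

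The use of boundedness of Fano varieties to bound links is taken from \cite{BCZ,BLZ,BCDP}. Bounded links, and the comparison of two rulings on the base of a conic bundle, also appear in the recent work \cite{OAI} on cubic fourfolds. The estimate of \S 2 rests on the weak positivity theorem of Viehweg and Campana, in the form of \cite{Fu}.

\section{Mori structures on the generic fibre}

In Subsection 1.1 we recall the Sarkisov program. Subsections 1.2 and 1.3 introduce an invariant of links over a curve and estimate it. In Subsection 1.4 we prove the boundedness statement and Theorem 0.3.\vspace{0.2cm}

{\bf 1.1. Links.} A class of varieties, pairs or morphisms is {\it bounded} if its members are geometric fibres of one family of finite type. A construction on the geometric generic fibre of such a family spreads out after a generically finite base change. By Noetherian induction we may therefore choose compactifications, resolutions and similar data in a bounded way. Results stated over $\CC$ apply to geometric generic fibres, whose ground fields are isomorphic to $\CC$.

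A {\it Mori structure} on $V$ is a Mori fibre space $Y\to T$ with an identification $\CC(Y)=\CC(V)$. We use the Sarkisov program \cite{HM} in the following form \cite[Theorem 4.28 and \S 3, in particular Corollary 3.6]{BLZ}. Any two Mori structures are joined by a chain of links. A link between $Y/T$ and $Y'/T'$ has a {\it base} $B$, with morphisms $T\to B\leftarrow T'$ that have connected fibres and commute with $Y\dashrightarrow Y'$. The geometric generic fibres of $Y$ and $Y'$ over $B$ are birational contractions of a terminal weak Fano variety.

{\bf Lemma 1.1.} {\it Fix $d$. Let $Y$ run through the birational contractions of terminal weak Fano varieties of dimension at most $d$. The surjective morphisms $Y\to T$ with connected fibres onto normal projective varieties form a bounded class.}

{\bf Proof.} Let $W\dashrightarrow Y$ be the contraction. The varieties $W$ are bounded \cite[Theorem 1.1]{Bi}, so $|-mK_W|$ is free for some $m=m(d)\geqslant2$. Let $H$ be the image on $Y$ of a general member. The pair $(Y,\frac1mH)$ is klt, its log canonical class is $\QQ$-trivial, and $H$ is big. Such pairs are bounded \cite[Theorem 1.3]{HX}.

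Consider an irreducible family in which they are dense. Its geometric generic fibre is of Fano type \cite[proof of Proposition 2.9]{HX}, so its nef cone is generated by finitely many semi-ample classes. After a base change and shrinking, these classes are semi-ample on all fibres. Since $H^1(\OO)=H^2(\OO)=0$, we may also assume that the spaces ${\rm Pic}\otimes\QQ=H^2(\cdot\,,\QQ)$ of all fibres are identified with the generic one. A class that is nef on one fibre is nef on the generic fibre. Hence every $Y\to T$ is the specialization of one of the finitely many contractions of the generic fibre. Noetherian induction finishes the proof. Q.E.D.

For the rest of \S 1, let $V\dashrightarrow S$ be a fibration whose geometric generic fibre $F$ is a non-rational rationally connected threefold. We allow $S$ to be a point, and set $k=\CC(S)$.

A structure $Y/T$ is {\it over $S$} if $k\subset\CC(T)$. Its {\it type} is then $\dim T-\dim S\in\{0,1,2\}$. A link is {\it over $S$} if $k\subset\CC(B)$. Its {\it level} is then $\dim B-\dim S$. All these subfields are algebraically closed in $\CC(V)$.\vspace{0.2cm}

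{\bf 1.2. Links of level one.} Let $E=\CC(B)$ be the field of a link of level one. Then $E\kk=\kk(x)$. By a {\it minimal surface} we mean a non-singular projective surface $\Phi$ over $E$, with function field $\CC(V)$ and $K_\Phi^2\geqslant1$, which is either a del Pezzo surface of Picard rank one or is equipped with a relatively minimal conic bundle. The generic fibres over $B$ of both ends of the link are minimal surfaces.

A geometrically rational surface with $K^2\geqslant5$ over the $C_1$-field $\kk(x)$ is rational, see \cite{Is}. As $F$ is not rational, $K^2_\Phi\leqslant4$. Thus a conic bundle $\Phi$ has $r=8-K_\Phi^2$ degenerate geometric fibres, where $4\leqslant r\leqslant7$.

Let $C\to\PP^1_\kk$ be the Galois cover given by the action of the absolute Galois group of $\kk(x)$ on the geometric Picard group of $\Phi$. The order of its group $\Gamma$ is bounded by an absolute constant. Over $\kk(C)$ we obtain a configuration of rational points:
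\begin{itemize}
\item a del Pezzo surface is the blow up of $\PP^2$ in the four standard points and points $(1:u_i:v_i)$;
\item a conic bundle degenerates over $0,1,\infty$ and points $u_i$ of $\PP^1$.
\end{itemize}
Call a point of $\PP^1_\kk$ {\it good} if, above it, $C$ is unramified and the configuration stays in general position (for a conic bundle: the points stay distinct). This does not depend on the normalization, because the Cremona or fractional linear transformations that change it preserve general position. Let $\Sigma(\Phi)$ be the finite set of the remaining points. A del Pezzo surface extends to a smooth family of del Pezzo surfaces exactly over the good points, and this extension is unique.

{\bf Lemma 1.2.} {\it The set $\Sigma(\Phi)$ is the same for all minimal surfaces over $E$.}

{\bf Proof.} By Iskovskikh's classification \cite[Theorems 2.5 and 2.6]{Is}, two minimal surfaces with $1\leqslant K^2\leqslant4$ are joined by links of the following kinds.

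(a) Geiser and Bertini involutions, including those exchanging two conic bundles with $K^2=1$ or 2. The two ends are isomorphic.

(b) Elementary transformations of conic bundles. They do not touch the degenerate fibres, so they change neither $C$ nor the configuration.

(c) The exchange of two conic bundles on a del Pezzo surface of degree 4. The cover $C$ is unchanged. Geometrically the surface is a double cover of $\PP^1\times\PP^1$ branched over a curve of genus one. The two quadruples of points are the branch points of its two projections, so they are projectively equivalent.

(d) The blow up of a rational point $p$ on a del Pezzo surface of degree 4, which gives a conic bundle with $r=5$, and its inverse. Again $C$ is unchanged. Write the surface as the blow up of five points $p_i$ on a conic $q$. The complement of the six lines through $p_1,\dots,p_4$ is identified with $M_{0,5}$ by sending $p_5$ to $(q;p_1,\dots,p_5)$. So general position is the same as non-degeneracy of this pointed conic. The fibres of the conic bundle are the cubics through the $p_i$ that are singular at $p$. The curve $q$ is a section, and it meets the degenerate fibres at its residual intersections with the lines $pp_i$. These five points are the images of the $p_i$ under an involution of $q$. Q.E.D.

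{\bf Lemma 1.3.} {\it Fix $N$, and assume that $\Sigma=\Sigma(\Phi)$ has at most $N$ points.

{\rm (i)} Let $\Phi$ be a del Pezzo surface. Let $U$ be the complement of the $(-1)$-curves of the fibres in its smooth model over $\PP^1_\kk\setminus\Sigma$. Then $U\to\PP^1$ belongs to a bounded class, and $U$ is of log general type.

{\rm (ii)} Let $\Phi$ be a conic bundle. Then the Brauer class of the corresponding conic fibration of $F$ is unramified on a non-singular model $U$ of its base, which belongs to a bounded class.}

{\bf Proof.} The part $C^0$ of $C$ over $\PP^1\setminus\Sigma$ belongs to a bounded class. The functions $u_i,v_i$ map $C^0$ to $\PP^1\setminus\{0,1,\infty\}$, so by the Hurwitz formula their degrees are at most $|\Gamma|N$. Hence the configurations are bounded.

In case (i), let $\widetilde U$ be the blow up of $C^0\times\PP^2$ along the configuration, with the $(-1)$-curves removed. In case (ii), let it be the complement of the configuration in $C^0\times\PP^1$. The group $\Gamma$ acts freely on $\widetilde U$, and this action is determined by the actions on $C^0$ and on the Picard lattice. So $U=\widetilde U/\Gamma$ is bounded.

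In case (ii), all components of the degenerate fibres are defined over $\kk(C)$. The Brauer class on $\widetilde U$ therefore comes from $\kk(C)$, and it vanishes by Tsen's theorem. Since $\widetilde U\to U$ is \'etale, the class is unramified on $U$.

In case (i), suppose that $\Sigma\subset\{0,\infty\}$. Then $C$ is a cyclic cover of ${\mathbb G}_m$ by ${\mathbb G}_m$ away from these points, and the $u_i,v_i$ are constant. So $F$ is birational to $(\Phi_0\times{\mathbb G}_m)/\Gamma$ for a del Pezzo surface $\Phi_0$ over $\kk$. The action is diagonal, since ${\rm Aut}\,\Phi_0$ is finite. This quotient is birational to $(\Phi_0/\Gamma)\times\PP^1$, hence rational, a contradiction. So $|\Sigma|\geqslant3$. Now $\widetilde U$ has a generically finite morphism to $(\PP^1\setminus\Sigma)\times M_{0,5}$, which is of log general type. Therefore $\widetilde U$ and $U$ are of log general type. Q.E.D.\vspace{0.2cm}

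{\bf 1.3. Two rulings.} Let $Y/T$ have type 2, and let $\alpha\in{\rm Br}\,\CC(T)$ be the class of the generic conic. The field $\CC(T)\kk$ is the function field of a rational surface over $\kk$. On a non-singular projective model $X$ of it, let $\Lambda_X$ be the reduced sum of the curves whose valuations restrict to valuations of $\CC(T)$ at which $\alpha$ is ramified. It contains the ramification curve of the geometric class $\overline\alpha=\alpha\otimes\kk$.

A {\it ruling} is a rational fibration of this surface into rational curves. Its {\it weight} is $(\Lambda_X\cdot f)$, where $X$ is any model on which the ruling is a morphism and $f$ is a fibre. If $Y/T$ is an end of a link of level one, the field $E$ of that link defines a ruling of weight $r\leqslant7$. Different fields define different rulings.

{\bf Lemma 1.4.} {\it Let $f_1,f_2$ be distinct rulings, of weights at most $7$ and $N$ respectively. Then $f_1$ has a model $\FF=\FF_0$ or $\FF_1$ with
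$$
(-K_\FF\cdot\Lambda_\FF)\leqslant78+2N.
$$
If $f_1$ comes from a minimal surface $\Phi$, then $|\Sigma(\Phi)|$ is bounded in terms of $N$.}

{\bf Proof.} Let $p=(f_1\cdot f_2)\geqslant1$, computed on a model where both rulings are morphisms. Realize the first ruling as a $\PP^1$-bundle $\FF\to\PP^1$ with fibre $f$, and let $H$ be the strict transform of the second pencil. An elementary transformation at a point of multiplicity $\nu>p/2$ of $H$ lowers $H^2\geqslant0$ by $\nu^2-(p-\nu)^2>0$. So we may assume that $(\FF,\frac2pH)$ is canonical. Write
$$
-K_\FF\equiv\tfrac2pH+\theta f.
$$
Let $X\to\FF$ resolve $H$. Then $K_X+\frac2pf_2+\theta f_1$ is numerically equivalent to an effective divisor. Intersecting with $f_2$ gives $\theta p\geqslant2$. Thus $-K_\FF$ is ample, and $\FF=\FF_0$ or $\FF_1$. From $H^2\geqslant0$ we get $\theta\leqslant2$. Also $(-K_\FF\cdot H)=p(4-\theta)\leqslant4p$.

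The curve $\Lambda_\FF$ is reduced and $(\Lambda_\FF\cdot f)\leqslant7$, so its multiplicities are at most 8. Hence $(\FF,\frac18\Lambda_\FF)$ is canonical, and
$$
((K_\FF+\tfrac18\Lambda_\FF)\cdot H)\leqslant((K_X+\tfrac18\Lambda_X)\cdot f_2)\leqslant N/8.
$$
So $(\Lambda_\FF\cdot H)\leqslant32p+N$, which gives $(-K_\FF\cdot\Lambda_\FF)\leqslant64+2N+14$.

It follows that $\Lambda_\FF\to\PP^1$ is \'etale outside a bounded number of fibres. The cover $C$ is the Galois closure of the horizontal components of $\Lambda_\FF$ together with their double covers given by the residues of $\overline\alpha$. These double covers ramify only at singular points of $\Lambda_\FF$ \cite[\S 3]{AM}. So all points of $\PP^1$ over which $\Lambda_\FF$ is \'etale are good. Q.E.D.\vspace{0.2cm}

{\bf 1.4. Boundedness.} Call a structure $Y/T$ over $S$ {\it initial} if one of the following holds:

(A) there is a morphism $T\to B$ with $\CC(B)=k$, such that the geometric generic fibre of $Y\to B$ is a birational contraction of a terminal weak Fano threefold;

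(B) the structure has type 2 and two distinct rulings of weight at most 7.

Structures of type 0, and both ends of a link of level 0, satisfy (A).

{\bf Proposition 1.1.} {\it Let $Y/T$ be joined to an initial structure by links over $S$. If it has type 1, the threefold $U$ of Lemma 1.3(i), with its map to $\PP^1$, belongs to a bounded class and is of log general type. If it has type 2, the class $\overline\alpha$ is unramified on a non-singular model $U$ of the base, belonging to a bounded class. These classes do not depend on $V$ or $S$.}

{\bf Proof.} First let the structure be initial. In case (A), the morphism $Y_\kk\to T_\kk$ is bounded by Lemma 1.1. For type 1, this bounds $|\Sigma|$, and Lemma 1.3 applies. For type 2, let $U$ be the non-singular open subset of $T_\kk$ over which the morphism is smooth. It has a bounded compactification $X$ with two distinct rulings, and $\Lambda_X$ lies in the boundary. So there are two rulings of bounded weight. In case (B), take $U=\FF\setminus\Lambda_\FF$ from Lemma 1.4.

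We also note the following. If a level-one link has an end with the same base field and generic fibre as an initial structure, then its set $\Sigma$ has bounded cardinality. For type 1 we have just seen this. For type 2, one of the two rulings of bounded weight differs from the ruling of the link, and Lemma 1.4 applies.

In general, take a shortest chain of links over $S$ from an initial structure to $Y/T$. Only its first member is initial, so it has no link of level 0. Links of level 2 change neither $\CC(T)$ nor $\alpha$. If all links have level 2, we are done.

Suppose that two successive links of level one, possibly separated by links of level 2, have different fields. The structure following the first of them has a base field containing both, so it satisfies (B). This is impossible. Therefore all links of level one have the same field $E$, and every structure of the chain defines a minimal surface over $E$. By Lemma 1.2 they have the same set $\Sigma$, whose cardinality is bounded by the previous paragraph. Lemma 1.3 completes the proof. Q.E.D.

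{\bf Remark 1.1.} A fibration into Fano threefolds has an initial structure. Take a relative minimal model of a resolution over $V$. It is terminal and $\QQ$-factorial, and it is a small modification of $V$ over the generic point of $S$. The minimal model program over $S$ \cite{BCHM} then gives a structure satisfying (A). If the class group of $F_\eta$ has rank one, this structure has type 0.

{\bf Proof of Theorem 0.3.} Let $S$ be a point. Suppose that $F$ has no initial structure. Then there are no structures of type 0 and no links of level 0. As in the proof above, all links of level one have the same field $E$. If such links exist, $E$ is contained in the base field of every structure. If not, all structures have the same base field. In both cases we get a subfield canonically attached to $F$, which gives (i).

Suppose now that $F$ has an initial structure. By Remark 1.1 this is so if $F$ is birational to a terminal Fano threefold. Lemma 1.1 and Proposition 1.1 bound the structures of types 0 and 1. For type 2, a conic is determined by its Brauer class, so it remains to bound the classes of order two on a bounded class of surfaces $U$. They come from the finite groups $H^2(U,\mu_2)$. On the geometric generic member of an irreducible family, each such class is represented by a conic, since period two implies index two over the function field of a surface (see \cite{Sa}). Spread out these finitely many conic fibrations. Over a dense open subset the groups $H^2(U,\mu_2)$ are locally constant, so these fibrations represent all the classes there. Noetherian induction gives (ii). Q.E.D.

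\section{Covering families of rational curves}

This section does not involve Mori fibre spaces. After some preliminaries in Subsection 2.1, we prove the main estimate in Subsection 2.2. Subsection 2.3 converts such estimates into a bound for the number of degenerate fibres.\vspace{0.2cm}

{\bf 2.1. Preliminaries.} A {\it covering family} on a non-singular projective variety $Z$ is a dominant morphism $P\times\PP^1\to Z$, with $P$ non-singular and irreducible. We write $R\colon\PP^1\to Z$ for a very general member. After shrinking $P$, the family lifts to any projective birational model of $Z$. We call it {\it transversal} if its general member misses any prescribed closed subset of codimension at least two.

{\bf Lemma 2.1.} {\it {\rm (i)} The bundle $R^*T_Z$ is nef. If $R$ is non-constant, then $(-K_Z\cdot R)\geqslant2$.

{\rm (ii)} If a reduced divisor $D$ has normal crossings near $R(\PP^1)$, then
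$$
((K_Z+D)\cdot R)\leqslant\sharp R^{-1}(D).
$$

{\rm (iii)} The family becomes transversal on some non-singular projective modification of $Z$.}

{\bf Proof.} The differential $\OO^{\dim P}\oplus\OO(2)\to R^*T_Z$ is generically surjective, which gives (i). In the same way, $R^*\Omega_Z(\log D)$ embeds into an extension of $\OO(\sharp R^{-1}(D)-2)$ by a trivial bundle, which gives (ii).

Only finitely many prime divisors of $P\times\PP^1$ have images of codimension at least two. Their valuations restrict to divisorial valuations of $\CC(Z)$. Choose a model on which all of these are realized by divisors, and shrink $P$. Now the preimage of a closed subset of codimension two contains no divisor, so it does not dominate $P$. Q.E.D.\vspace{0.2cm}

{\bf 2.2. Direct images.} Let $f\colon Z\to S$ be a surjective morphism of non-singular projective varieties with connected fibres, and $D$ a reduced normal crossing divisor on $Z$. Consider a covering family on $Z$ such that $\sharp R^{-1}(D)\leqslant c$, and such that the curves $\rho=f\circ R$ are non-constant and form a transversal family on $S$. Set
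$$
\kappa=(-K_S\cdot\rho)\geqslant2,\qquad L_m=m(K_{Z/S}+D),
$$
$$
{\cal W}_m=\rho^*f_*\OO_Z(L_m),\qquad {\cal W}'_m=\rho^*f_*\OO_Z(L_m-D).
$$
The direct images are torsion free, hence locally free along $\rho$.

{\bf Proposition 2.1.} {\it For $m\geqslant1$ the bundles ${\cal W}_m$ and ${\cal W}'_m$ are nef. If ${\cal W}_m$ has rank $w$, then each of its summands $\OO(a)$ satisfies}
$$
0\leqslant a\leqslant m(c+\kappa)+3w\kappa.
$$

{\bf Proof.} If $(Z,\Theta)$ is log canonical and $m(K_Z+\Theta)$ is Cartier, the sheaf $f_*\OO_Z(m(K_{Z/S}+\Theta))$ is weakly positive \cite[Theorem 1.1]{Fu}. Apply this to $\Theta=D$ and to $\Theta=(1-\frac1m)D$. Since $\rho$ lies in the locally free locus and passes through a very general point, both pull backs are nef.

Let $I$ be the image of $R^*T_Z\to\rho^*T_S$, and let $Q$ be the dual of the kernel. Thus $Q$ is $R^*\Omega_{Z/S}$ modulo torsion. The subsheaf $I$ is nef and has full rank. Hence $0\leqslant\deg I\leqslant\kappa$, and its colength is at most $\kappa$. If $Q^\vee$ has a quotient $\OO(-e)$, then $R^*T_Z$ has a quotient of degree $\deg I-e$. As $R^*T_Z$ is nef, all summands of $Q$ have degree at most $\kappa$.

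Take a summand $\OO(a)\subset{\cal W}_m$. For general $t\in\PP^1$ it gives a non-zero section of $L_m$ on the fibre $Z_{\rho(t)}$, up to a scalar. Let $j$ be its order of vanishing at $R(t)$. At a general point, the rank of the map from a linear system to $j$-jets increases strictly with $j$ until the map is injective. Therefore $j<w$. The leading terms of these sections form a non-zero rational section $\tau$ of
\begin{equation}\label{lead}
\Sym^jQ\otimes R^*\OO_Z(L_m)\otimes\OO(-a).
\end{equation}

We bound the poles of $\tau$. Let $\ell$ be the colength of $I$ at a point $t_0$. Choose local coordinates $(x,y)$ at $R(t_0)$, with $\dim S$ variables $y$, such that the minor $\delta=\det(\partial f/\partial y)$ has order $\ell$ along $R$ at $t_0$. Where $\delta\neq0$, the $x_i$ are coordinates on the fibres, with coordinate vector fields
$$
\xi_i=\frac{\partial}{\partial x_i}+\frac1\delta\sum_h b_{ih}\frac{\partial}{\partial y_h},
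$$
where the $b_{ih}$ are regular. A local generator of $\OO(a)$ has the form $\sum c_\nu(t)s_\nu$, where the $c_\nu$ are regular and the $s_\nu$ are regular sections of $L_m$ near $R(t_0)$. Trivialize $L_m$ there. Up to constants, the coefficients of $\tau$ at the monomials $dx^J$, $|J|=j$, are
$$
\sum_\nu c_\nu(t)\,(\xi^Js_\nu)(R(t)).
$$
The functions $\delta^{2j}\xi^Js_\nu$ are regular. So $\tau$ has a pole of order at most $2j\ell$ at $t_0$, and at most $2j\kappa$ poles in all.

Comparing with the degrees of the summands of (\ref{lead}), we obtain $a\leqslant j\kappa+(L_m\cdot R)+2j\kappa$. Finally, $(L_m\cdot R)\leqslant m(c+\kappa)$ by Lemma 2.1(ii). Q.E.D.\vspace{0.2cm}

{\bf 2.3. Counting degenerate fibres.} For a linear map $M\colon\Sym^e\CC^w\to\CC^{w'}$, let $X_M\subset\PP^{w-1}$ be the reduced zero set of the forms in its kernel.

{\bf Lemma 2.2.} {\it Let the entries of $M(t)$ be polynomials of degree at most $h\geqslant1$. Outside a set of at most $Ch$ points of $\PP^1$, where $C=C(e,w,w')$, the family $X_{M(t)}$ has a simultaneous resolution, and its non-singular loci form a topologically locally trivial fibration.}

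{\bf Proof.} Both properties hold over a dense open subset of any irreducible family. So the affine space of all $M$ has a finite stratification over whose strata they hold. We may assume that each stratum is given, in its closure, by the non-vanishing of one polynomial $q$. The generic point of the curve $M(t)$ lies in some stratum. The curve leaves this stratum only at infinity and at the zeros of $q(M(t))$, of which there are at most $h\deg q$. Q.E.D.

\section{Exclusion of horizontal links}

In this section we prove Theorem 0.1. Subsection 3.1 constructs a covering family from a link that is not over $S$. Subsections 3.2 and 3.3 count the singular points of $\GG$ on its members. Subsection 3.4 derives the contradiction.

For a curve $\rho\colon\PP^1\to S$ through a very general point, let $b(\rho)$ be the number of points at which the monodromy $\gamma$ of $\rho^*\GG$ satisfies $\gamma^2\neq1$. From now on, all bounds depend only on $n$.

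{\bf Proposition 3.1.} {\it Let $V/S$ be a fibration into Fano threefolds with $\GG\neq0$. Assume that some Mori structure on $V$ is not over $S$. Then a non-singular projective modification $S^+\to S$ carries a transversal covering family of non-constant curves $\rho$ with}
$$
b(\rho)\leqslant C_n\kappa,\qquad\kappa=(-K_{S^+}\cdot\rho).
$$

The proof occupies Subsections 3.1--3.3.\vspace{0.2cm}

{\bf 3.1. The first horizontal link.} Since $\GG\neq0$, the geometric generic fibre is non-rational and \S 1 applies. Join the initial structure of Remark 1.1 by links to a structure that is not over $S$. Let $B$ be the base of the first link that is not over $S$, and let $Y/T$ be the structure from which it starts. Then Proposition 1.1 applies to $Y/T$, and
$$
k\subset\CC(T),\qquad k\not\subset\CC(B).
$$
Let $\overline b$ be the geometric generic point of $B$. By Lemma 1.1, the morphism $Y_{\overline b}\to T_{\overline b}$ is bounded, and both varieties are rationally connected.

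We use the following observation. For a bounded class of non-singular open subsets of rationally connected varieties there is a number $c$ such that two general points of each member are joined by a rational curve with at most $c$ points outside it. Indeed, choose non-singular compactifications and very free curves in a bounded way, and let $c$ bound their intersection numbers with the boundary. On an open subset of $T_{\overline b}$ or $Y_{\overline b}$, some element of $k$ is non-constant, so it is non-constant on a general such curve. Spreading the curves out over a generically finite cover of $B$, we get a covering family whose images $\rho$ in $S$ are non-constant. By Lemma 2.1(iii) we choose $S^+$ so that the curves $\rho$ form a transversal family.

Suppose that $Y/T$ has type 0, so that $T$ is birational to $S$. Choose a resolution of $Y_{\overline b}$ in a bounded way. Apply the observation to the non-singular open subset of $T_{\overline b}$ over which this resolution is smooth, and spread out the resolution together with the curves. The pull back of $V$ by $\rho$ is then birational to a family of non-singular projective threefolds over the complement of at most $c$ points. Hence $b(\rho)\leqslant c$.

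For the other two types, let $T^0\subset T$ be the largest non-singular open subset over which $Y\to T$ is smooth.\vspace{0.2cm}

{\bf 3.2. Del Pezzo fibrations.} Let $Y/T$ have type 1. Let $Y^0$ be the preimage of $T^0$, with the $(-1)$-curves of all fibres removed. Its fibre over $\overline b$ is bounded. Subsection 3.1 gives a covering family of curves $R$ with at most $c$ points outside $Y^0$, and the modification $S^+$.

The threefold $U$ of Proposition 1.1 is canonically attached to the generic fibre of $Y/T$, so it descends to a variety $U_k$ over $k$. Choose a non-singular projective model $T'$ of $T$ that maps to $T$ and to $S^+$. Next, choose a non-singular projective model $Z$ of $Y$ that maps to $Y$ and to $T'$, and whose generic fibre $Z_k$ over $S^+$ dominates a compactification of $U_k$. Let $D$ be the closure of the complement in $Z_k$ of the preimage of $U_k$. We may assume that $D$ is a simple normal crossing divisor.

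By uniqueness of smooth del Pezzo models, $Y^0\times_TT'_k$ is an open subset of $U_k$. So $D$ does not meet the preimage of $Y^0$, and $\sharp R^{-1}(D)\leqslant c$. Thus Proposition 2.1 applies to $Z\to S^+$.

The ranks of the ${\cal W}_m$ are the logarithmic plurigenera of $U$, so they are bounded for each $m$. As $U$ is of log general type, there is an absolute constant $m$ such that $|L_m|$ defines a birational map on the general fibre $Z_s$ \cite[Theorem 1.3]{HMX}. The logarithmic volume of $U$ is bounded, so the degree of the image is at most a constant $e$. The image is therefore the zero set of the forms of degree $e$ vanishing on it. These forms are the kernel of the multiplication map
$$
M\colon\Sym^e{\cal W}_m\to{\cal W}_{em}.
$$
Split ${\cal W}_m$ and ${\cal W}_{em}$ into line bundles and trivialize them over ${\mathbb A}^1$. By Proposition 2.1, the entries of $M(t)$ are polynomials of degree at most a constant times $\kappa$. The family $X_{M(t)}$ is birational to the pull back of $V$ by $\rho$. By Lemma 2.2, the monodromy of $\rho^*\GG$ is trivial outside at most $C_n\kappa$ points.\vspace{0.2cm}

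{\bf 3.3. Conic bundles.} Let $Y/T$ have type 2. Subsection 3.1 gives a covering family of curves $R$ on $T$ with at most $c$ points outside $T^0$, and the modification $S^+$.

By \cite[Theorem 1.13]{Sa}, $Y/T$ is square birational to a standard conic bundle $g\colon Y'\to Z$, where we may assume that $Z$ maps to $T$ and to $S^+$. Its discriminant $\Lambda$ has normal crossings and is the ramification divisor of $\alpha$. So $\Lambda$ does not meet the preimage of $T^0$. Let $D\subset\Lambda$ be the union of the components that dominate $S^+$ and on whose geometric generic fibres $\overline\alpha$ is ramified. Then $\sharp R^{-1}(D)\leqslant c$, and Proposition 2.1 applies. Let $s\in S^+$ be very general, and set $A=K_{Z_s}+D_s$.

{\it Step 1: the cohomology.} The conic bundle $Y'_s\to Z_s$ has non-singular total space. The double cover parameterizing the components of its degenerate fibres is \'etale over the non-singular locus $\Lambda_s^{\rm sm}$, and is ramified on both branches of each node. Let ${\cal N}$ be the associated local system of rank one on $\Lambda_s^{\rm sm}$. Since $Z_s$ is rational, the Leray spectral sequence gives
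$$
H^3(Y'_s,\QQ)=H^1_c(\Lambda^{\rm sm}_s,{\cal N}).
$$
A component of $\Lambda_s-D_s$ has trivial double cover, so it is non-singular and disjoint from the other components. One of the two ruled surfaces over it can be blown down to a non-singular curve. Hence this component contributes only a Jacobian factor, and
\begin{equation}\label{incl}
\GG_s\subset H^1_c(D_s^{\rm sm},{\cal N}),
\end{equation}
compatibly with monodromy. As ${\cal N}$ is non-trivial on each component $D_i$ of $D_s$, this component contributes to the right hand side a space of dimension
\begin{equation}\label{dim}
-\chi(D_i\cap D_s^{\rm sm})=\deg\omega_{D_s}|_{D_i}=(A\cdot D_i).
\end{equation}
In particular, $(A\cdot D_i)\geqslant0$ for all $i$, and $(A\cdot D_s)>0$.

{\it Step 2: the class $A$ is big.} Since $H^1(K_{Z_s})=0$ and $H^0(\omega_{D_s})\neq0$, the class $A$ is effective. A curve on which $A$ is negative is not contained in $D_s$, so it is a $(-1)$-curve disjoint from $D_s$. Contracting such curves changes neither $D_s$ nor the spaces $H^0(mA)$. For this step we may thus assume that $A$ is nef.

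Suppose that $A^2=0$. Then $(K_{Z_s}\cdot A)<0$, and $h^0(mA)\to\infty$ by Riemann--Roch. By the Hodge index theorem, $A$ is proportional to the fibre $f$ of a base point free pencil. Then $(K_{Z_s}\cdot f)=-2$ and $(D_s\cdot f)=2$. So $Y'_s$ is birational to a conic bundle surface over $\CC(x)$ with two degenerate fibres. Such a surface has $K^2=6$ and is rational, a contradiction.

Hence $A$ is big. For $m\geqslant2$, the Kawamata--Viehweg theorem applied to $mA-D_s=K_{Z_s}+(m-1)A$ gives
\begin{equation}\label{quot}
H^0(mA)/H^0(mA-D_s)=H^0(D_s,\omega_{D_s}^m).
\end{equation}

{\it Step 3: the ranks are bounded.} \'Etale locally, $\overline\alpha$ is the symbol $(x,y)$ at a node $xy=0$ of its ramification curve, and it is trivial at every other point. Blowing up a node adds the exceptional curve to the ramification curve and creates two nodes of the same kind. Blowing up any other point adds nothing. In both cases, logarithmic pluricanonical forms pull back to forms with logarithmic poles along the new ramification curve. Pass to a model dominating a compactification of the surface $U$ of Proposition 1.1. There the ramification curve lies over the boundary. So $h^0(mA)$ is at most the $m$-th logarithmic plurigenus of $U$, which is bounded for each $m$.

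{\it Step 4: the monodromy.} Let ${\cal Q}_m$ be the quotient ${\cal W}_m/{\cal W}'_m$ modulo torsion. By Proposition 2.1, ${\cal Q}_m$ is nef and $\deg{\cal Q}_m\leqslant\deg{\cal W}_m$. So the degrees of its summands lie between 0 and $\kappa$ times a constant depending on $m$ and $n$. By (\ref{quot}), its general fibre is $H^0(\omega^m_{D_s})$ for $m\geqslant2$.

The system $|\omega_{D_s}^3|$ contracts exactly the components with $(A\cdot D_i)=0$. Its image is the disjoint union of finitely many points and of the stable models of the connected components of genus at least two. By Riemann--Roch, the total degree of the image is at most $e=2\,{\rm rk}\,{\cal Q}_3$. So for $s=\rho(t)$ the image is $X_{M(t)}$, where
$$
M\colon\Sym^e{\cal Q}_3\to{\cal Q}_{3e}
$$
is the multiplication map. By Lemma 2.2, the non-singular loci of the $X_{M(t)}$ form a locally trivial fibration outside at most $C_n\kappa$ points.

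Let $t_0$ be any other point, and ${\mathbb D}^*$ a small punctured disc around it. By (\ref{dim}), the contracted components do not contribute to (\ref{incl}). The other components of $D_s^{\rm sm}$ map isomorphically onto components of the non-singular locus of $X_{M(t)}$. Over ${\mathbb D}^*$, each of them therefore forms a topological product $X^0\times{\mathbb D}^*$. On this product, ${\cal N}$ is given by a character $\pi_1(X^0)\times{\mathbb Z}\to\{\pm1\}$. So the monodromy around $t_0$ acts on $H^1_c(X^0,{\cal N})$ by a sign, and $\gamma^2=1$ by (\ref{incl}). Hence $b(\rho)\leqslant C_n\kappa$. Q.E.D. for Proposition 3.1.\vspace{0.2cm}

{\bf 3.4. End of the proof of Theorem 0.1.} If $\GG=0$, then $K_S$ is pseudo-effective and $S$ is not uniruled. The general fibre of any Mori structure is rationally connected, so it maps to a point of $S$, as required.

Let $\GG\neq0$, and suppose that some structure is not over $S$. Take the family of Proposition 3.1, and let $\Delta^+$ be the strict transform of $\Delta$ on $S^+$. The curve $\rho$ meets $\Delta^+$ only at general points of its components. So every intersection point of multiplicity one is counted by $b(\rho)$. Lemma 2.1(ii) gives
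$$
(\Delta^+\cdot\rho)-\kappa\leqslant\sharp\rho^{-1}(\Delta^+)\leqslant\tfrac12\left((\Delta^+\cdot\rho)+b(\rho)\right).
$$
Therefore $(\Delta^+\cdot\rho)\leqslant(C_n+2)\kappa$. Set $\varepsilon_n=1/(C_n+3)$. For $\varepsilon\leqslant\varepsilon_n$ we get
$$
((K_{S^+}+\varepsilon\Delta^+)\cdot\rho)<0.
$$
But $(S,\varepsilon\Delta)$ is canonical, so $K_{S^+}+\varepsilon\Delta^+$ is the sum of the pull back of $K_S+\varepsilon\Delta$ and an effective divisor. It is pseudo-effective, hence non-negative on a covering family. This contradiction proves Theorem 0.1.

The first two claims of Corollary 0.1 follow at once. If the class group of $F_\eta$ has rank one, then $k$ is the base field of a Mori structure by Remark 1.1. So is $\chi^*k$, for any $\chi\in\Bir V$. The theorem gives $k\subset\chi^*k$. The same holds for $\chi^{-1}$, so $\chi^*k=k$. Q.E.D.

\section{Fibrations into cubic threefolds}

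To deduce Theorem 0.2 we identify the divisor $\Delta$ in Subsection 4.1 and bound its singularities in Subsection 4.2. The intermediate Jacobian of a non-singular cubic threefold $F$ is indecomposable and is not a Jacobian \cite{CG}, so $G(F)=H^3(F,\QQ)$.\vspace{0.2cm}

{\bf 4.1. The degeneracy divisor.}

{\bf Lemma 4.1.} {\it The divisor $\Delta$ is the support of ${\cal D}$.}

{\bf Proof.} Restricting to a general complete intersection curve, we may assume that $\dim S=1$. The total space stays non-singular. Near a singular fibre $F_0$ its equation is $\varphi_0+t\varphi_1+\dots=0$, where $\varphi_1$ has no zeros on $\Sing F_0$. Hence $\Sing F_0$ is finite. Let $\mu_i$ be the Milnor numbers, and let $\lambda_i$ be the Lefschetz numbers of the squares of the local monodromies.

Suppose that $\gamma^2=1$. The monodromy is trivial in even degrees, so the Lefschetz number of its square equals $\chi(F)$. Removing the contribution of the non-singular locus of $F_0$ from both sides, we get
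\begin{equation}\label{lef}
\sum_i\lambda_i=\sum_i(1-\mu_i).
\end{equation}
By A'Campo's formula \cite{AC}, $\lambda_i=0$ at a point of multiplicity 3. At a double point with projectivized tangent cone $q\subset\PP^3$, the same formula gives $\lambda_i=2\chi(\PP^3\setminus q)\in\{0,2\}$. So (\ref{lef}) forces all $\mu_i=1$.

Now $\gamma$ is a product of Picard--Lefschetz transvections in pairwise orthogonal vanishing cycles $v_i$. These are non-zero, because all vanishing cycles of nodes are conjugate up to sign and they generate $H^3(F,\QQ)$. Then
$$
\langle\gamma^2x-x,x\rangle=\pm2\sum_i\langle x,v_i\rangle^2
$$
is not identically zero, a contradiction. Q.E.D.\vspace{0.2cm}

{\bf 4.2. Multiplicities of the discriminant.}

{\bf Lemma 4.2.} {\it For every $s\in S$ we have $\mult_s{\cal D}\leqslant80$.}

{\bf Proof.} Near $s$, the equation of $V$ is a map $\psi$ to the affine space of cubic forms. Let ${\cal H}$ be the discriminant hypersurface in that space. Set $\varphi=\psi(s)\in{\cal H}$, and let $\Pi$ be the image of $d\psi_s$. As $V$ is non-singular, the forms in $\Pi$ have no common zero on $\Sing\{\varphi=0\}$.

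The tangent hyperplane to ${\cal H}$ at a general point consists of the forms vanishing at the node of the corresponding cubic. So every limit of tangent hyperplanes at $\varphi$ consists of the forms vanishing at some point of $\Sing\{\varphi=0\}$. In particular, no such limit contains $\Pi$.

Suppose that $\Pi$ lies in the tangent cone to ${\cal H}$ at $\varphi$. By Whitney's condition (a) at a general point of $\Pi$, some limit of tangent hyperplanes of the reduced cone contains $\Pi$. Every such hyperplane is also a limit of tangent hyperplanes of ${\cal H}$ at $\varphi$ \cite{LT}, a contradiction. Thus the initial form of the discriminant at $\varphi$ does not vanish on $\Pi$, and $\mult_s{\cal D}=\mult_\varphi{\cal H}\leqslant80$. Q.E.D.

{\bf Proof of Theorem 0.2.} Set $\varepsilon=\min(\varepsilon_n,1/80)$ and $\delta_n=\varepsilon/80$. By the two lemmas, $\varepsilon\Delta$ has multiplicity at most 1 at every point, so $(S,\varepsilon\Delta)$ is canonical. They also give ${\cal D}\leqslant80\Delta$, so $K_S+\varepsilon\Delta$ is pseudo-effective. The generic fibre has class group of rank one. Hence Theorem 0.1 and all of Corollary 0.1 apply. For a hypersurface of bidegree $(l,3)$ in $\PP^n\times\PP^4$, the divisor ${\cal D}$ has degree $80l$, which gives the last claim. Q.E.D.

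\begin{thebibliography}{99}\small

\bibitem{AC} N.~A'Campo, La fonction z\^eta d'une monodromie, Comment. Math. Helv. {\bf 50} (1975).

\bibitem{AM} M.~Artin, D.~Mumford, Some elementary examples of unirational varieties which are not rational, Proc. London Math. Soc. {\bf 25} (1972).

\bibitem{Bi} C.~Birkar, Singularities of linear systems and boundedness of Fano varieties, Ann. of Math. {\bf 193} (2021).

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. {\bf 23} (2010).

\bibitem{BCDP} J.~Blanc, I.~Cheltsov, A.~Duncan, Yu.~Prokhorov, Birational self-maps of threefolds of (un)-bounded genus or gonality, arXiv:1905.00940.

\bibitem{BLZ} J.~Blanc, S.~Lamy, S.~Zimmermann, Quotients of higher-dimensional Cremona groups, Acta Math. {\bf 226} (2021).

\bibitem{BCZ} G.~Brown, A.~Corti, F.~Zucconi, Birational geometry of 3-fold Mori fibre spaces, arXiv:math/0307301.

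\bibitem{CG} H.~Clemens, P.~Griffiths, The intermediate Jacobian of the cubic threefold, Ann. of Math. {\bf 95} (1972).

\bibitem{Fu} O.~Fujino, Notes on the weak positivity theorems, Adv. Stud. Pure Math. {\bf 74} (2017); arXiv:1406.1834.

\bibitem{HM} C.~Hacon, J.~McKernan, The Sarkisov program, J. Algebraic Geom. {\bf 22} (2013).

\bibitem{HMX} C.~Hacon, J.~McKernan, C.~Xu, ACC for log canonical thresholds, Ann. of Math. {\bf 180} (2014).

\bibitem{HX} C.~Hacon, C.~Xu, Boundedness of log Calabi--Yau pairs of Fano type, Math. Res. Lett. {\bf 22} (2015); arXiv:1410.8187.

\bibitem{Is} V.~A.~Iskovskikh, Factorization of birational maps of rational surfaces from the viewpoint of Mori theory, Russian Math. Surveys {\bf 51} (1996).

\bibitem{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu, Birational invariants from Hodge structures and quantum multiplication, arXiv:2508.05105.

\bibitem{LT} L\^e D.~T., B.~Teissier, Limites d'espaces tangents en g\'eom\'etrie analytique, Comment. Math. Helv. {\bf 63} (1988).

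\bibitem{NO} J.~Nicaise, J.~C.~Ottem, Tropical degenerations and stable rationality, Duke Math. J. {\bf 171} (2022).

\bibitem{OAI} OpenAI, Irrational cubic fourfolds with geometric K3 categories, preprint (2026), github.com/openai/math.

\bibitem{P98} A.~V.~Pukhlikov, Birational automorphisms of three-dimensional algebraic varieties with a pencil of del Pezzo surfaces, Izv. Math. {\bf 62} (1998).

\bibitem{P15} A.~V.~Pukhlikov, Birationally rigid Fano fibre spaces. II, Izv. Math. {\bf 79} (2015).

\bibitem{P17} A.~V.~Pukhlikov, Birational geometry of algebraic varieties fibred into Fano double spaces, Izv. Math. {\bf 81} (2017).

\bibitem{P24} A.~V.~Pukhlikov, Birationally rigid Fano--Mori fibre spaces, arXiv:2305.16219.

\bibitem{Sa} V.~G.~Sarkisov, On conic bundle structures, Math. USSR-Izv. {\bf 20} (1983).

\end{thebibliography}

\end{document}
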